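\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\br}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfL}{\mathsf L}
\newcommand{\sfP}{\mathsf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\SL}{\operatorname{SL}}
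\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Ergodic theorems for Anosov groups]{Pointwise ergodic theorems for Anosov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform averages on the Riemannian balls of a Zariski dense Borel Anosov subgroup $\Ga$ of a semisimple real algebraic group satisfy the pointwise ergodic theorem in $L^p$, $p>1$, in every probability measure preserving action. This is deduced from a multi-parameter maximal inequality and ergodic theorem for the elements of $\Ga$ whose Cartan projection lies in a bounded window moving to infinity in the limit cone. For windows moving along an interior ray, and for the balls of any smooth convex gauge, we show that the pointwise ergodic theorem holds if and only if a drift class in $H_1(\Ga,\br)$ vanishes. In particular, there is a thin subgroup of $\SL_3(\Z)$ for which it holds along Riemannian balls and fails along matrix norm balls.
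\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Suppose that a Zariski dense discrete subgroup $\Ga$ of a non-compact connected semisimple real algebraic group $G$ acts on a standard probability space $(X,m)$, preserving $m$. Write $\pi(\ga)f(x)=f(\ga^{-1}x)$, and let $\E f$ be the conditional expectation of $f$ on the $\Ga$-invariant sets. If $o$ is the base point of the symmetric space $G/K$, the Riemannian ball averages of $f$ are
\begin{equation}\label{balls}
\beta_Tf=\frac{1}{\#\{\ga\in\Ga: d(o,\ga o)\le T\}}\sum_{\ga\in\Ga,\ d(o,\ga o)\le T}\pi(\ga)f .
\end{equation}
When $G$ is simple and $\Ga$ is a lattice, Gorodnik and Nevo \cite{GN} proved that $\beta_Tf\to\E f$ almost everywhere for $f\in L^p(X)$, $p>1$, and that the same is true for matrix norm balls. They induce the action to $G$ and apply ergodic theorems for $G$, of the kind obtained by Margulis, Nevo and Stein \cite{MNS}. If $\Ga$ has infinite covolume, the induced action has infinite measure and this method does not apply. One is then left with the following case of the ball averaging problem (see \cite{Ne}): does
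\begin{equation}\label{question}
\lim_{T\to\infty}\beta_Tf(x)=\E f(x)\quad\text{for almost every $x\in X$}
\end{equation}
hold in every action, and does the answer depend on the shape of the balls?

For word metrics, almost everywhere convergence of spherical averages of even radius is known for free groups by Nevo and Stein \cite{NS} and Bufetov \cite{Bu}, and for a class of Fuchsian groups by Bufetov, Klimenko and Series \cite{BKS}. For hyperbolic groups with a roughly geodesic metric, Bowen and Nevo \cite{BN} proved the maximal inequality for balls (see also \cite{FN}). When the horofunction boundary is the Gromov boundary, they also constructed pointwise ergodic families of measures on shells, which are not claimed to be uniform. We know of no earlier result giving \eqref{question} for a Zariski dense subgroup of infinite covolume in higher rank.

In this paper we answer both questions for the groups introduced by Labourie \cite{La} and Guichard and Wienhard \cite{GW}. The term \emph{Anosov subgroup} will always refer to a Zariski dense subgroup which is Anosov for a minimal parabolic subgroup; see \eqref{anosov}. Examples are the Zariski dense Schottky groups, Hitchin groups, and convex cocompact subgroups of rank one groups. From now on $\Ga<G$ is an Anosov subgroup.

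\begin{thm}\label{m1}
For every probability measure preserving action of $\Ga$, every $1<p<\infty$ and every $f\in L^p(X)$, we have $\|\sup_T|\beta_Tf|\|_p\le C_p\|f\|_p$, and
$$\lim_{T\to\infty}\beta_Tf=\E f\quad\text{almost everywhere and in $L^p(X)$.}$$
\end{thm}
No mixing or spectral gap assumption is made on the action.

\medskip
\noindent{\bf Averages over Cartan windows.}
Let $\mu:G\to\fa^+$ be the Cartan projection, $r=\dim\fa$ the rank of $G$, $\ii$ the opposition involution, and $\LL\subset\fa^+$ the limit cone of $\Ga$. Fix a bounded set $B\subset\fa$ with non-empty interior and Lebesgue null boundary. For $v\in\fa$, put
$$\Ga_v=\{\ga\in\Ga:\mu(\ga)\in v+B\},\qquad \sigma_vf=\frac1{\#\Ga_v}\sum_{\ga\in\Ga_v}\pi(\ga)f,$$
where an average over the empty set is zero. The sets $\Ga_v$ are the higher rank counterparts of spherical shells. Let $[\ga]$ be the class of $\ga$ in $H:=H_1(\Ga,\br)$. We define the \emph{homological drift} of $v\in\inte\LL$ by
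\begin{equation}\label{drift}
\sfh(v)=\lim_{t\to\infty}\frac{1}{t\,\#\Ga_{tv}}\sum_{\ga\in\Ga_{tv}}[\ga]\in H .
\end{equation}
The limit exists, does not depend on $B$, is smooth in $v$, and satisfies $\sfh(\ii v)=-\sfh(v)$ (Corollary \ref{driftcor}). For a cone $\CC\subset\inte\LL\cup\{0\}$ and $R\ge1$, set
$$\CC(R)=\{v\in\CC-\{0\}:\|\sfh(v)\|\le R\|v\|^{1/2}\}.$$

\begin{thm}\label{m2}
Let $\CC\subset\inte\LL\cup\{0\}$ be a closed cone and let $1<p<\infty$. For every probability measure preserving action of $\Ga$, there exists $C>0$ such that for all $R\ge1$ and $f\in L^p(X)$,
$$\Big\|\sup_{v\in\CC(R)}|\sigma_vf|\Big\|_p\le CR^{C}\|f\|_p .$$
Moreover, $\sigma_vf\to\E f$ almost everywhere and in $L^p(X)$ as $v\to\infty$ in $\CC(R)$.
\end{thm}

The size of such windows, and of the related tubes and balls, is governed by local limit theorems; see Sambarino \cite{Sa1}, Edwards, Lee and Oh (\cite{ELO}, \cite{ELO2}), and Chow and Oh \cite{CO}. If $\psi$ is the linear form tangent to the growth indicator at $v$, then $\Ga_v$ makes up only a proportion of order $\|v\|^{-(r-1)/2}$ of the shell $\psi(\mu(\ga))=\psi(v)+O(1)$, and $\psi$ changes with the direction of $v$. Hence for $r\ge2$, Theorem \ref{m2} cannot be obtained by dominating $\sigma_v$ by ball averages.

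\medskip
\noindent{\bf Example.}
If $\ii$ is trivial, as it is for $\operatorname{Sp}_{2n}(\br)$ and for products of rank one groups, then $\sfh=0$ and $v$ may tend to infinity in $\CC$ without restriction. For instance, let $\rho_1,\dots,\rho_r$ be faithful convex cocompact representations of a group into $\operatorname{PSL}_2(\br)$ whose product is Zariski dense. Then the averages over
$$\{\ga: t_j\le d(o,\rho_j(\ga)o)\le t_j+1\text{ for all } 1\le j\le r\}$$
converge almost everywhere as $(t_1,\dots,t_r)\to\infty$ in $\CC$.

\medskip
\noindent{\bf The homological obstruction.}
By a \emph{gauge} we mean a convex, positively homogeneous function $N:\fa\to\br$ which is positive on $\LL-\{0\}$ and of class $C^2$ on $\inte\fa^+$. Let $\beta_T^N$ be the average over
$$\Ga(T)=\{\ga\in\Ga:N(\mu(\ga))\le T\}.$$
The growth indicator attains its maximum on $\{N=1\}$ at a single vector $u_N$, and $u_N\in\inte\LL$ (see Section \ref{sec.erg}).

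\begin{thm}\label{m3}
Let $N$ be a gauge.
\begin{enumerate}
\item If $\sfh(u_N)=0$, then the conclusions of Theorem \ref{m1} hold for $\beta^N_T$.
\item If $\sfh(u_N)\ne0$, then there is an ergodic action in which the maximal inequality for $\beta^N_T$ fails for all $p<\infty$, and in which $\beta_T^N\one_A$ diverges on a set of positive measure for some measurable $A\subset X$.
\end{enumerate}
For $u\in\inte\LL$, the same alternative holds for the family $(\sigma_{Tu})_{T>0}$, according to whether or not $\sfh(u)=0$.
\end{thm}

If $N\circ\ii=N$, then $\ii u_N=u_N$ and hence $\sfh(u_N)=0$. Theorem \ref{m1} is the case $N=\|\cdot\|$. The model for Theorem \ref{m3} is the theorem of Bellow, Jones and Rosenblatt \cite{BJR} on convolution powers of a measure on $\Z$, where the role of $\sfh$ is played by the mean. In contrast with the case of lattices, the second alternative occurs for standard balls:

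\begin{cor}\label{m4}
There is a Zariski dense free subgroup $\Ga<\SL_3(\Z)$ for which the pointwise ergodic theorem holds in $L^p$, $p>1$, along Riemannian balls, but fails in $L^\infty$ along the operator norm balls $\{\ga\in\Ga:\|\ga\|\le e^T\}$.
\end{cor}

\noindent{\bf On the proofs.}
We regard the Poincar\'e series $\sum_\ga e^{-z(\mu(\ga))}\ga$, where $z$ is a complex linear form, as an element of $\ell^1(\Ga)$. A version of the spike construction of Connell and Muchnik \cite{CM} expresses the critical series through the Green function of a random walk with an exponential moment. Transfer operators, used as in the work of Guivarc'h and Le Page (see \cite{BQ}) and Lalley \cite{Lal}, then write the series near a critical form as a quotient $D^{-1}E$ of two rapidly decaying elements of $\ell^1(\Ga)$.

The main step is to show that, when the drift is small, $\pi(D)$ behaves in every action like the symbol of a heat operator. This extends the sector estimate for centered random walks of Dungey \cite{Du}. It follows that a smoothed version of $\sigma_v$ is a smooth operator-valued function of $\log\|v\|$, $v/\|v\|$ and $\sfh(v)/\|v\|^{1/2}$, with bounded derivatives. We compare it with a symmetric heat semigroup, using Stein's Littlewood--Paley theory \cite{St} and the bootstrap of Nagel, Stein and Wainger \cite{NSW}. To pass from windows to balls, we integrate in the coordinates $v=tu+\sqrt t z$, as is done for counting in \cite{Sa1} and \cite{ELO}. The Gaussian decay in $z$ absorbs the polynomial loss in Theorem \ref{m2}.

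\medskip
\noindent{\bf Organization}: Section \ref{sec.cartan} collects the facts about Cartan projections that we use. The random walk is constructed in Section \ref{sec.ren}, and the Poincar\'e series is studied in Section \ref{sec.poin}. Section \ref{sec.llt} contains the local limit estimates, and Section \ref{sec.max} a general criterion for maximal inequalities. The results stated above are proved in Section \ref{sec.erg}.

\section{Cartan projections of Anosov groups}\label{sec.cartan}
Fix a finite symmetric generating set $S$ of $\Ga$. Let $|g|$ be the word length, and $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$ the Gromov product. Let $\alpha_1,\dots,\alpha_r$ be the simple roots. By \cite{KLP} and \cite{BPS}, the Anosov property is equivalent to the existence of $a,C>0$ such that
\begin{equation}\label{anosov}
\alpha_j(\mu(\ga))\ge a|\ga|-C\quad\text{for all $\ga\in\Ga$ and $1\le j\le r$}.
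\end{equation}
The group $\Ga$ is non-elementary and word hyperbolic. We write $\overline\Ga=\Ga\cup\partial\Ga$ for its Gromov compactification. The Jordan projection is $\lambda(g)=\lim_n\mu(g^n)/n$, and $\LL$ is the asymptotic cone of $\mu(\Ga)$. Recall that $\mu(g^{-1})=\ii\mu(g)$ and $d(o,go)=\|\mu(g)\|$.

The action of $\Ga$ on $(X,m)$ is fixed, and $\HH=L^2(X)$. For $M\in\ell^1(\Ga)$, we write $\pi(M)=\sum_gM(g)\pi(g)$ and $M^\circ=\sum_gM(g)$. We identify $H^*$ with $\operatorname{Hom}(\Ga,\br)$, and we equip $H$ with the sup norm in some basis. The notation $A\ll A'$ means $|A|\le CA'$ for a constant $C$, and $A\asymp A'$ means $A\ll A'\ll A$.

\subsection*{The growth indicator}
For $v\ne0$, Quint's growth indicator is $\psi_\Ga(v)=\|v\|\inf_{\mathcal D}\tau_{\mathcal D}$. Here $\mathcal D$ ranges over the open cones containing $v$, and $\tau_{\mathcal D}$ is the abscissa of convergence of $\sum_{\mu(\ga)\in\mathcal D}e^{-s\|\mu(\ga)\|}$. We set $\psi_\Ga(0)=0$.

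\begin{thm}\label{known}
\begin{enumerate}
\item {\rm(\cite{Be1}, \cite{Be2})} The cone $\LL$ is convex with non-empty interior. The Jordan projections of any Zariski dense subgroup of $G$, in particular of $[\Ga,\Ga]$, generate a dense subgroup of $\fa$.
\item {\rm\cite{Qu}} The function $\psi_\Ga$ is concave, upper semicontinuous and $\ii$-invariant. It is non-negative on $\LL$, positive on $\inte\LL$, and equal to $-\infty$ outside $\LL$.
\item {\rm(\cite[Propositions 4.6 and 4.11]{PS}, \cite{Sa2})} The function $\psi_\Ga$ is analytic on $\inte\LL$. For $u\in\inte\LL$, its differential $\psi_u\in\fa^*$ satisfies $\psi_u(u)=\psi_\Ga(u)$, and $\psi_u>\psi_\Ga$ outside $\br_{\ge0}u$. If a linear form $\psi\ge\psi_\Ga$ satisfies $\psi(u)=\psi_\Ga(u)>0$, then $u\in\inte\LL$ and $\psi=\psi_u$.
\end{enumerate}
\end{thm}

In particular, $\psi_u>0$ on $\LL-\{0\}$. We parametrize directions by the smooth hypersurface
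$$U=\{u\in\inte\LL:\psi_\Ga(u)=1\}.$$
Let $\ell$ be a continuous, positively homogeneous function on $\fa$, and $\mathcal D$ a closed cone. By the definition of $\psi_\Ga$ and compactness,
\begin{equation}\label{conv}
\sum_{\mu(\ga)\in\mathcal D}e^{-\ell(\mu(\ga))}<\infty\quad\text{if $\ell>\psi_\Ga$ on $\mathcal D-\{0\}$},
\end{equation}
while the sum over all of $\Ga$ diverges if $\ell<\psi_\Ga$ at some point.

\subsection*{The Cartan cocycle}
For $g,x\in\Ga$, put $\sfb(g,x)=\mu(gx)-\mu(x)$. Then $\sfb(gg',x)=\sfb(g,g'x)+\sfb(g',x)$ and $\|\sfb(g,x)\|\ll|g|$.

\begin{lem}\label{holder}
For $0<\alpha\le a$ and $g,x,y\in\Ga$, we have
\begin{align}
\|\sfb(g,x)-\sfb(g,y)\|&\ll_\alpha e^{\alpha(|g|-(x|y))},\label{h1}\\
\|\mu(gx)-\mu(g)-\mu(x)\|&\ll 1+(g^{-1}|x).\label{h2}
\end{align}
\end{lem}
\begin{proof}
By \cite{Ti} (see also \cite{BQ}), there are representations $\rho_1,\dots,\rho_r$ of $G$ on Euclidean spaces such that the functions $\log\|\rho_j(g)\|$ are linear coordinates of $\mu(g)$, and the ratio of the two largest singular values of $\rho_j(g)$ is $e^{\alpha_j(\mu(g))}$. By \eqref{anosov}, $\rho_j(x)/\|\rho_j(x)\|$ is within $O(e^{-a|x|})$ of an operator $A$ of rank one and norm one. Since $\|A_1AA_2\|=\|A_1A\|\,\|AA_2\|$ for all operators $A_1,A_2$, we obtain
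\begin{equation}\label{second}
\|\mu(sxs')-\mu(sx)-\mu(xs')+\mu(x)\|\ll e^{-a|x|}\quad\text{for }s,s'\in S.
\end{equation}
If $z_0,\dots,z_n$ is a geodesic from $x$ to $y$, then
$$|z_t|\ge\max(|x|-t,\,|y|-n+t)=(x|y)+|t-t_0|$$
for some $t_0\in\br$. Summing \eqref{second} along it gives \eqref{h1} for $g\in S$. The general case follows from the cocycle identity, since $(g'x|g'y)\ge(x|y)-|g'|$.

Let $g_j$ be the suffix of length $j$ of a shortest word for $g$, and $x_l$ the prefix of length $l$ of a shortest word for $x$. Then $\mu(gx)-\mu(g)-\mu(x)$ is the sum over $j,l$ of second differences as in \eqref{second}, taken at $g_jx_l$. As $|g_jx_l|\ge\max(|j-l|,\,j+l-2(g^{-1}|x))$, this gives \eqref{h2}.
\end{proof}

By \eqref{h1}, $\sfb(g,\cdot)$ extends continuously to $\overline\Ga$. If $g$ has infinite order and attracting fixed point $g^+\in\partial\Ga$, then
\begin{equation}\label{period}
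\sfb(g,g^+)=\lim_{n\to\infty}\big(\mu(g^{n+1})-\mu(g^n)\big)=\lambda(g).
\end{equation}

\section{A renewal equation}\label{sec.ren}
In this section and the next two, we fix $u_0\in U$ and set
$$\psi_0=\psi_{u_0},\qquad w(g)=e^{-\psi_0(\mu(g))},\qquad Z(t)=\sum_{g\in\Ga}w(g)e^{-t|g|}.$$
There exists $c_0>0$ such that
\begin{equation}\label{wbasic}
w(g)\ll e^{-c_0|g|},\qquad Z(t)<\infty\ \text{ for }t>0,\qquad Z(0)=\infty .
\end{equation}
The first two claims follow from \eqref{anosov} and \eqref{conv}. For the third, \eqref{h2} shows that $Z_n=\sum_{|g|=n}w(g)$ satisfies $Z_{n+n'}\ll Z_nZ_{n'}$. If $Z_n$ tended to zero, it would therefore do so exponentially. Then $\sum w^{1-t}$ would converge for some $t>0$, although $(1-t)\psi_0(u_0)<\psi_\Ga(u_0)$.

The proof of the next proposition follows the method of \cite{CM}, carried out on $\Ga$ instead of on its boundary.

\begin{prop}\label{renewal}
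There exist a probability measure $\sfp$ on $\Ga$ whose support contains $S\cup\{e\}$, a non-zero function $\sfq\ge0$ on $\Ga$, and $\e>0$, such that $\sum_g(\sfp(g)+\sfq(g))e^{\e|g|}<\infty$ and
$$w=\sum_{n\ge0}\sfp^{*n}*\sfq .$$
\end{prop}
\begin{proof}
Define the spikes $s_g(x)=w(g)w(g^{-1}x)/w(x)$. Given $x$, let $(x_t)$ be a geodesic from $e$ to $x$. For $|g|=n$, put $t=\lfloor(g|x)\rfloor$ and $g'=x_t^{-1}g$. By hyperbolicity, $x_t$ is at bounded distance from all three sides of a geodesic triangle with vertices $e,x,g$. Hence $|g'|=n-t+O(1)$, and \eqref{h2} gives $s_g(x)\asymp w(g')w(g'^{-1})$. For fixed $n$ and $x$, the map $g\mapsto g'$ has fibers of bounded size, because $g'$ determines $t$ up to a bounded error. By \eqref{wbasic}, there are thus $C_1,c_1>0$ such that for all $n$ and $x$,
\begin{equation}\label{spike}
\sum_{|g|=n}s_g(x)e^{c_0(n-(g|x))/2}\le C_1,\qquad s_{x_n}(x)\ge c_1\ \text{ if }|x|\ge n .
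\end{equation}

Let $L\ge2$ be a large integer with $2^{1/L}\le e^{c_0/2}$. Set $\Sigma_k=\{g:|g|\in\{kL,kL+1\}\}$ and $c_2=1/(24C_1)$, and define
$$F_0=1,\qquad F_{k+1}=F_k-c_2\sum_{g\in\Sigma_k}F_k(g)s_g .$$
We claim that $\frac12F_{k}\le F_{k+1}\le F_{k}$ for all $k$, and that
\begin{equation}\label{reg}
|\log F_k(x)-\log F_k(y)|\le e^{-a((x|y)-kL)}\quad\text{whenever }(x|y)\ge kL .
\end{equation}
Suppose that $F_0,\dots,F_k$ have these properties. For $g\in\Sigma_k$ and $x\in\Ga$, put $j=\min(k,\lfloor(g|x)/L\rfloor)$. Then
$$F_k(g)\le F_j(g)\le3F_j(x)\le3\cdot2^{k-j}F_k(x)\le6e^{c_0(|g|-(g|x))/2}F_k(x).$$
So \eqref{spike} yields $\frac12F_k\le F_{k+1}\le F_k$. Next let $(x|y)\ge(k+1)L$, and put $\eta=e^{-a((x|y)-kL)}\le e^{-aL}$. By \eqref{reg} and \eqref{h1}, replacing $x$ by $y$ multiplies $F_k(x)$ and each $s_g(x)$, $g\in\Sigma_k$, by $1+O(\eta)$, with a constant independent of $k$ and $L$. Therefore
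$$|F_{k+1}(y)-F_{k+1}(x)|\ll\eta F_k(x)\le2\eta F_{k+1}(x).$$
If $L$ is large, then $|\log F_{k+1}(y)-\log F_{k+1}(x)|\le e^{aL}\eta$. This proves the claim.

If $|x|\ge kL$, the term $g=x_{kL}$ alone gives $F_{k+1}(x)\le(1-c_1c_2/3)F_k(x)$. Hence $F_k\le(1-c_1c_2/3)^k$ on $\{|x|\ge kL\}$. Define $\sfp=c_2F_kw$ on $\Sigma_k$, $\sfp=0$ outside $\bigcup_k\Sigma_k$, and $\sfq=w\lim_kF_k$. By \eqref{wbasic}, both have an exponential moment, and by construction
$$w=\sfp*w+\sfq .$$
Summing against $e^{-t|\cdot|}$, we see that $Z(t)-\sum\sfq(g)e^{-t|g|}$ lies between the two numbers $Z(t)\sum\sfp(g)e^{\pm t|g|}$. As $Z(t)\to\infty$ when $t\to0$, we get $\sfp^\circ=1$. Finally, $\sfp^{*n}\to0$ pointwise since $\Ga$ is infinite, and $w$ vanishes at infinity. So $\sfp^{*n}*w\to0$ pointwise, and iterating the last display completes the proof.
\end{proof}

Fix $0<\alpha<\min(a,c_0,\e/5)$.

\begin{lem}\label{contract}
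There exist $n_0\ge1$ and $0<\e_1\le\alpha$ such that for all $x,y\in\Ga$,
$$\sum_g\sfp^{*n_0}(g)e^{\e_1|g|}e^{-\alpha(gx|gy)}\le\tfrac12e^{-\alpha(x|y)}.$$
\end{lem}
\begin{proof}
Let $QF(x)=\sum_g\sfp(g)e^{-\alpha(|gx|-|x|)}F(gx)$. Since $\sfq\ne0$, Proposition \ref{renewal} gives $\sum_n\sfp^{*n}\ll w$. With $(x_t)$ as above, write $g=g'x_t^{-1}$, where $t=\lfloor(g^{-1}|x)\rfloor$. Then $|gx|-|x|=|g'|-t+O(1)$ and $w(g)\ll w(g')e^{-c_0t}$. Thus $F=\sum_{n\ge0}Q^n1$ satisfies
$$1\le F\ll Z(\alpha)\sum_{t\ge0}e^{(\alpha-c_0)t}<\infty .$$
As $QF=F-1\le(1-\|F\|_\infty^{-1})F$, it follows that $Q^n1\to0$ uniformly. Choose $n_0$ with $Q^{n_0}1\le\frac14$. Since
$$(gx|gy)-(x|y)=\tfrac12(|gx|-|x|)+\tfrac12(|gy|-|y|),$$
the Cauchy--Schwarz inequality gives the lemma with $\e_1=0$ and constant $\frac14$. Inserting $e^{\e_1|g|}$ increases the constant by at most $\sum_g\sfp^{*n_0}(g)(e^{\e_1|g|}-1)e^{\alpha|g|}$, which tends to zero with $\e_1$.
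\end{proof}

\section{Poincar\'e series in the group algebra}\label{sec.poin}
Let $\Omega$ be the set of $\zeta\in\fa^*\otimes\mathbb C$ such that $\psi_0+\Re\zeta>\psi_\Ga$ on $\fa-\{0\}$. For $\zeta\in\Omega$, \eqref{conv} allows us to define
$$\sfP_\zeta=\sum_{\ga\in\Ga}e^{-(\psi_0+\zeta)(\mu(\ga))}\,\ga\in\ell^1(\Ga).$$

\subsection*{Transfer operators}
Let $\mathcal A$ be the convolution algebra with norm $\sum_g|M(g)|e^{\e_1|g|}$. Let $V$ be either $\mathcal A$, on which $\Ga$ acts by right multiplication, or the Hilbert space $\HH^*$, on which it acts on the right by $\ell\cdot g=\ell\circ\pi(g)$. Denote by $\mathcal B(V)$ the Banach space of functions $F:\Ga\to V$ with finite norm $\|F\|_\infty+|F|_\alpha$, where
$$|F|_\alpha=\sup_{x,y\in\Ga}e^{\alpha(x|y)}\|F(x)-F(y)\| .$$
Such functions extend continuously to $\overline\Ga$, and bounded subsets of $\mathcal B(V)$ are equicontinuous. Define
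$$\sfL_\zeta F(x)=\sum_g\sfp(g)e^{-\zeta(\sfb(g,x))}F(gx)\cdot g .$$
By \eqref{h1}, the term indexed by $g$ is an operator on $\mathcal B(V)$ of norm $\ll(1+\|\zeta\|)\sfp(g)e^{(2\alpha+C\|\Re\zeta\|)|g|}$. So $\sfL_\zeta$ is bounded and holomorphic in $\zeta$ for $\|\Re\zeta\|$ small, which we assume from now on. The power $\sfL_\zeta^n$ is given by the same formula with $\sfp^{*n}$ in place of $\sfp$. Hence by Lemma \ref{contract} and \eqref{h1},
\begin{equation}\label{LY}
|\sfL_{i\xi}^{n_0}F|_\alpha\le\tfrac12|F|_\alpha+C\|\xi\|\,\|F\|_\infty\quad\text{for }\xi\in\fa^* .
\end{equation}
Taking $V=\mathcal A$, Proposition \ref{renewal} shows that for $\zeta\in\Omega$,
\begin{equation}\label{PL}
\sfP_\zeta=\sum_{x\in\Ga}\sum_{n\ge0}\sfq(x)e^{-\zeta(\mu(x))}\,(\sfL_\zeta^n1)(x)\cdot x ,
\end{equation}
with absolute convergence in $\ell^1(\Ga)$.

\begin{prop}\label{high}
There is a holomorphic operator-valued function on an open neighborhood $\Omega'$ of $i(\fa^*-\{0\})$ which agrees with $\pi(\sfP_\zeta)$ on $\Omega\cap\Omega'$.
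\end{prop}
\begin{proof}
The set of $\zeta$ for which $\sfL_\zeta$ has spectral radius less than one on $\mathcal B(\HH^*)$ is open, and \eqref{PL} gives the required function there. So it suffices to show that this set contains $i\xi$ for $\xi\ne0$.

The operator $\sfL=\sfL_{i\xi}$ does not increase $\|\cdot\|_\infty$, so it is power bounded by \eqref{LY}. Suppose that its spectral radius is one. Then it has an approximate eigenvalue $z$ with $|z|=1$. By \eqref{LY}, we may normalize the approximate eigenvectors $F_n$ so that
$$\|F_n\|_\infty=1,\qquad|F_n|_\alpha\ll1,\qquad\|\sfL F_n-zF_n\|_\infty\to0 .$$
Passing to a subsequence, we may assume that $\|F_n(x_*)\|\to1$ for some $x_*\in\overline\Ga$, and that $\langle F_n(x),F_n(y)\rangle$ converges uniformly to a continuous kernel $\Theta(x,y)$.

Up to $o(1)$, the vector $z^kF_n(x_*)$ is the $\sfp^{*k}$-average of the vectors $e^{-i\xi(\sfb(g,x_*))}F_n(gx_*)\cdot g$, which lie in the unit ball of a Hilbert space. So for $\sfp^{*k}(g)>0$, each of them equals $z^kF_n(x_*)+o(1)$. Taking $g=e$ gives $z=1$, and we deduce that
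$$F_n(gx)\cdot g=e^{i\xi(\sfb(g,x))}F_n(x)+o(1)\quad\text{for }g\in\Ga,\ x\in\Ga x_* .$$
The closure of $\Ga x_*$ contains $\partial\Ga$. Hence for $x,y\in\partial\Ga$,
$$\Theta(x,x)=1,\qquad\Theta(gx,gy)=e^{i\xi(\sfb(g,x)-\sfb(g,y))}\Theta(x,y).$$
Every $\Ga$-orbit in $\partial\Ga\times\partial\Ga$ accumulates on the diagonal, so $|\Theta|=1$ on $\partial\Ga\times\partial\Ga$. Since $\Theta$ is positive semidefinite, the equality case of the Cauchy--Schwarz inequality gives $\Theta(x,y)=\vartheta(x)\overline{\vartheta(y)}$ with $|\vartheta|=1$. Thus $e^{i\xi(\sfb(g,x))}\vartheta(x)/\vartheta(gx)$ does not depend on $x\in\partial\Ga$, and it is a character of $\Ga$. By \eqref{period}, $e^{i\xi(\lambda(g))}=1$ for all $g\in[\Ga,\Ga]$. Theorem \ref{known}(1) now forces $\xi=0$.
\end{proof}

\begin{prop}\label{low}
There are holomorphic maps $\zeta\mapsto D_\zeta$ and $\zeta\mapsto E_\zeta$ from a neighborhood of $0$ to $\mathcal A$, real for real $\zeta$, such that $D_0=1-\sfp$, $E_0=\sfq$, and
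$$D_\zeta*\sfP_\zeta=E_\zeta\quad\text{for $\zeta\in\Omega$ near $0$}.$$
Moreover, the function $k(\zeta,\chi)=\sum_gD_\zeta(g)e^{-\chi(g)}$ has negative definite Hessian at the origin of $\fa^*\times H^*$.
\end{prop}
\begin{proof}
Let $\nu$ be a $\sfp$-stationary probability measure on $\partial\Ga$. Its support is $\Ga$-invariant, hence equal to $\partial\Ga$. On $\mathcal B(\mathcal A)$, let $\Pi F=F-\int F\,d\nu$. The seminorm $|\cdot|_\alpha$ is an equivalent norm on the range of $\Pi$. As $\sfL_0$ preserves the constant functions, $(\Pi\sfL_0)^n=\Pi\sfL_0^n$. So by \eqref{LY}, $1-\Pi\sfL_\zeta$ is invertible on the range of $\Pi$ for $\zeta$ near $0$. Put
$$\Phi_\zeta=1+(1-\Pi\sfL_\zeta)^{-1}\Pi\sfL_\zeta1 .$$
Then $\Phi_0=1$, $\int\Phi_\zeta\,d\nu=1$, and $\Phi_\zeta-\sfL_\zeta\Phi_\zeta$ is a constant $D_\zeta\in\mathcal A$. Since $\sfL_\zeta$ commutes with left multiplication by $\mathcal A$, we have $D_\zeta*\sfL_\zeta^n1=\sfL_\zeta^n\Phi_\zeta-\sfL_\zeta^{n+1}\Phi_\zeta$. When we multiply \eqref{PL} by $D_\zeta$, the sum over $n$ therefore telescopes. The remainder tends to zero because $\|\sfL^n_\zeta\Phi_\zeta(x)\|_{\ell^1}\ll\|\sfL_\zeta^n1(x)\|_{\ell^1}$. This proves the first assertion, with
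$$E_\zeta=\sum_x\sfq(x)e^{-\zeta(\mu(x))}\Phi_\zeta(x)\cdot x .$$

Now fix $(\xi,\chi)\in\fa^*\times H^*$. Put $\mathsf c(g,x)=\xi(\sfb(g,x))+\chi(g)$ and $k_t=k(t\xi,t\chi)$. Applying the character $e^{-t\chi}$ to $\Phi_{t\xi}$, we obtain real functions $\varphi_t$ with $\varphi_0=1$, $\int\varphi_t\,d\nu=1$ and
$$\varphi_t(x)-\sum_g\sfp(g)e^{-t\mathsf c(g,x)}\varphi_t(gx)=k_t .$$
Denote derivatives at $t=0$ by primes, and let $\tilde{\mathsf c}(g,x)=\mathsf c(g,x)+\varphi'(x)-\varphi'(gx)$. One differentiation gives $\sum_g\sfp(g)\tilde{\mathsf c}(g,x)=k'$ for all $x$. Differentiating twice and integrating, we get by stationarity
\begin{align*}
-k''&=\iint\big(\mathsf c^2-2\mathsf c\,\varphi'(gx)\big)\,d\sfp\,d\nu\\
&=\iint\big(\tilde{\mathsf c}-\varphi'(x)\big)^2\,d\sfp\,d\nu-\int(\varphi')^2\,d\nu=\iint\tilde{\mathsf c}^{\,2}\,d\sfp\,d\nu ,
\end{align*}
where the last step uses $\int\varphi'\,d\nu=0$. If $k''=0$, then the cocycle $\tilde{\mathsf c}$ vanishes on $S\times\partial\Ga$, and hence on $\Ga\times\partial\Ga$. By \eqref{period}, $\xi\circ\lambda+\chi=0$ on $\Ga$. Restricting to $[\Ga,\Ga]$ gives $\xi=0$, and then $\chi=0$.
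\end{proof}

\subsection*{The critical hypersurface and the drift}
Write
$$k(\zeta)=D_\zeta^\circ,\qquad h(\zeta)=-\sum_gD_\zeta(g)[g]\in H\otimes\mathbb C,\qquad\zeta_u=\psi_u-\psi_0 .$$

\begin{lem}\label{critical}
For $u\in U$ near $u_0$, we have $k(\zeta_u)=0$ and $dk(\zeta_u)\xi=\kappa_u\xi(u)$ for all $\xi\in\fa^*$, where $\kappa_u>0$ depends smoothly on $u$. Moreover, the Hessian of $\psi_\Ga$ at $u$ is negative definite on $\ker\psi_u$.
\end{lem}
\begin{proof}
For real $\zeta\in\Omega$ near $0$, we have $k(\zeta)=E_\zeta^\circ/\sfP_\zeta^\circ>0$. Take $\zeta=\zeta_u+t\psi_u$ and let $t\downarrow0$. By \eqref{wbasic} applied to $u$, $\sfP_\zeta^\circ\to\infty$, so $k(\zeta_u)=0$. If $\xi(u)>0$, then $\zeta_u+t\xi\in\Omega$ for small $t>0$, by Theorem \ref{known}(2),(3). Hence $dk(\zeta_u)\xi\ge0$ for all such $\xi$, which gives the formula with some $\kappa_u\ge0$. If $\kappa_{u_0}$ were zero, then $k\le0$ near $0$ by Proposition \ref{low}, whereas $k(t\psi_0)>0$. So $\kappa_u>0$ near $u_0$.

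The formula shows that $u$ is a smooth function of $\psi_u$. So $u\mapsto\psi_u$ is an immersion of $U$; that is, the kernel of the Hessian of $\psi_\Ga$ meets $T_uU=\ker\psi_u$ trivially. As $\psi_\Ga$ is concave, the last claim follows.
\end{proof}

For $u\in U$ near $u_0$, we set $\sfh(u)=h(\zeta_u)/\kappa_u$. We will see in Corollary \ref{driftcor} that this agrees with \eqref{drift}.

\begin{lem}\label{LD}
For such $u$ and every $\eta>0$, there exists $c>0$ such that
$$\#\{\ga\in\Ga:\psi_u(\mu(\ga))\le T,\ \|[\ga]-T\sfh(u)\|>\eta T\}\ll e^{(1-c)T}.$$
\end{lem}
\begin{proof}
Let $\chi\in H^*$ be small and non-zero. The Dirichlet series
$$\sum_\ga e^{-\chi(\ga)}e^{-(1+s)\psi_u(\mu(\ga))}$$
has positive coefficients, and it converges for $\Re s>C\|\chi\|$. By Proposition \ref{low}, its product with
$$k(\zeta_u+s\psi_u,\chi)=\kappa_u\big(s+\chi(\sfh(u))\big)+O(|s|^2+\|\chi\|^2)$$
extends holomorphically to a disc about $0$ which does not depend on $\chi$. By Landau's theorem, the abscissa of convergence is a singularity of the series. So the series converges at $s=-\chi(\sfh(u))+C'\|\chi\|^2$ for a suitable constant $C'$ independent of $\chi$. Consequently,
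$$\sum_{\psi_u(\mu(\ga))\le T}e^{-\chi([\ga]-T\sfh(u))}\ll_\chi e^{(1+C'\|\chi\|^2)T}.$$
Now apply Markov's inequality, taking for $\chi$ small positive and negative multiples of the coordinate functions of $H$.
\end{proof}

\section{Local limit estimates}\label{sec.llt}
For $v=Tu$ with $T\ge1$ and $u\in U$, and for a bounded function $\phi$ on $\fa$, define
$$M^\phi_v=T^{(r-1)/2}\sum_{\ga\in\Ga}e^{-(1+1/T)\psi_u(\mu(\ga))}\phi(\mu(\ga)-v)\,\ga\in\ell^1(\Ga).$$
This definition does not involve $u_0$. Let $\mathcal S$ be the space of functions $\phi(z)=\int_{\fa^*}\hat\phi(\xi)e^{-i\xi(z)}\,d\xi$ with $\hat\phi\in C_c^\infty(\fa^*)$. For $\phi\in\mathcal S$,
\begin{equation}\label{fourier}
M_v^\phi=T^{(r-1)/2}\int_{\fa^*}\hat\phi(\xi)e^{iT\xi(u)}\,\sfP_{\zeta_u+\psi_u/T+i\xi}\,d\xi .
\end{equation}
Write $\phi=\phi_0+\phi_1$ in $\mathcal S$, where $\hat\phi_0$ is supported in a ball about $0$ and $\hat\phi_1$ vanishes near $0$. In this section, the radius of that ball is first taken small enough. Then $u$ is restricted to a small enough neighborhood of $u_0$, and $T$ is taken large enough. The symbol $\partial$ stands for an iterated derivative of any order, possibly zero, in $\log T$, in $u$, and in a further parameter $y$ introduced below. Constants may depend on its order.

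By Proposition \ref{high} and repeated integration by parts in \eqref{fourier},
\begin{equation}\label{highpart}
\|\partial\,\pi(M_v^{\phi_1})\|\ll T^{-1}.
\end{equation}
Evaluating on the constant function, we also get $(M_v^{\phi_1})^\circ\ll T^{-1}$.

To treat $\phi_0$, let $\omega$ range over the annihilator of $u_0$ in $\fa^*$, and put $J_u\omega=\omega-\omega(u)\psi_u$, so that $(J_u\omega)(u)=0$. We substitute $\xi=\tau\psi_u/T+J_u\omega/\sqrt T$ with $\tau\in\br$, and set
$$s=\frac{1+i\tau}{T},\quad\eta=\frac{i\omega}{\sqrt T},\quad\zeta=\zeta_u+s\psi_u+J_u\eta,\quad\varrho=1+|\tau|+\|\omega\|^2 .$$
On the support of $\hat\phi_0$, the ratio $\varrho/T$ is as small as we wish. If $\pi(D_\zeta)$ is invertible there, Proposition \ref{low} gives
\begin{equation}\label{lowpart}
\pi(M_v^{\phi_0})=j(u)\iint e^{i\tau}\hat\phi_0(\xi)\,\big(T\pi(D_\zeta)\big)^{-1}\pi(E_\zeta)\,d\tau\,d\omega ,
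\end{equation}
where the Jacobian factor $j(u)$ is smooth and positive. The same formula holds for the trivial representation.

Call a function \emph{tame} if it is a smooth function of $(u,s,\eta)$. Since $T\partial_Ts=-s$, $T\partial_T\eta=-\eta/2$ and $\partial_\tau s=i/T$, a tame function $\Psi$ satisfies $\partial_\tau^n\partial\Psi\ll T^{-n}\le\varrho^{-n}$. By Lemma \ref{critical} and Taylor's formula,
$$Tk(\zeta)=(1+i\tau)\Psi_0+\sum_{j,l}\omega_j\omega_l\Psi_{jl}$$
with tame coefficients. Hence
\begin{equation}\label{scalar}
\begin{gathered}
\partial_\tau^n\partial\big(Tk(\zeta)\big)\ll\varrho^{1-n},\\
Tk(\zeta)=\kappa_u(1+i\tau)+Q_u(\omega)+O\big(\varrho\sqrt{\varrho/T}\big),
\end{gathered}
\end{equation}
where $Q_u(\omega)=-\frac12d^2k(\zeta_u)(J_u\omega,J_u\omega)$. The form $Q_u$ is positive definite by Proposition \ref{low}, so $|Tk(\zeta)|\asymp\varrho$.

\subsection*{The total mass}
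We first derive the scalar local limit theorem (cf.\ \cite{Sa1}, \cite{ELO}, \cite{ELO2}), with the uniformity in the direction that we need.

\begin{prop}\label{LLT}
There is a continuous function $c:U\to(0,\infty)$ such that
$$\lim_{T\to\infty}(M_{Tu}^\phi)^\circ=c(u)\int_\fa\phi\quad\text{for all }\phi\in\mathcal S,$$
and, with $c_B(u)=c(u)\int_Be^{1+\psi_u}$,
$$\#\Ga_{Tu}\sim c_B(u)\,T^{-(r-1)/2}e^T .$$
Both statements hold uniformly for $u$ in compact subsets of $U$.
\end{prop}
\begin{proof}
Let $T\to\infty$ and $u\to u_0$. In \eqref{lowpart} for the trivial representation, integrate by parts $n$ times in $\tau$, with $n$ large. By \eqref{scalar}, the integrand becomes $O(\varrho^{-1-n})$. So $(M_v^\phi)^\circ$ tends to $j(u_0)\hat\phi(0)\sfq^\circ$ times
$$\iint e^{i\tau}(i\partial_\tau)^n\frac{1}{\kappa_{u_0}(1+i\tau)+Q_{u_0}(\omega)}\,d\tau\,d\omega=\frac{2\pi}{\kappa_{u_0}}\int e^{-1-Q_{u_0}(\omega)/\kappa_{u_0}}\,d\omega .$$
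This limit has the form $c(u_0)\int\phi$ with $c(u_0)>0$.

The functional $\phi\mapsto(M_v^\phi)^\circ$ is a positive measure $\mathfrak m_v$ on $\fa$. Take $\phi\ge0$ in $\mathcal S$ which is positive on $\overline B$. Since $e^{i\xi}\phi\in\mathcal S$ for every $\xi\in\fa^*$, L\'evy's continuity theorem shows that $\phi\,\mathfrak m_v$ converges weakly to $c(u_0)\phi\,dz$. So the limit formula also holds for $F=e^{1+\psi_0}\one_B$. Directly from the definition,
\begin{equation}\label{compare}
T^{(r-1)/2}e^{-T}\one_{\Ga_v}=(1+o(1))M_v^F\quad\text{uniformly on $\Ga$},
\end{equation}
and the asymptotic for $\#\Ga_v$ follows. Since $u_0$ is arbitrary and the limits hold jointly as $T\to\infty$ and $u\to u_0$, the function $c$ is continuous and the convergence is locally uniform.
\end{proof}

\begin{cor}\label{driftcor}
The limit \eqref{drift} exists, and it equals $h(\zeta_u)/\kappa_u$ for $u\in U$ near $u_0$. The resulting map $\sfh:\inte\LL\to H$ is smooth, homogeneous of degree one and independent of $B$, and $\sfh\circ\ii=-\sfh$.
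\end{cor}
\begin{proof}
On $\Ga_{Tu}$ we have $\psi_u(\mu(\ga))=T+O(1)$ and $\|[\ga]\|\ll T$. So the first claim follows from Lemma \ref{LD} and Proposition \ref{LLT}. Inversion maps the window $v+B$ to the window $\ii v+\ii B$ and changes the sign of $[\ga]$, which gives the last identity. The remaining claims are immediate.
\end{proof}

\subsection*{Operator estimates}
Define $\nabla:\HH\to\HH^S$ by $\nabla f=(\pi(g)f-f)_{g\in S}$, so that $\|\pi(g)f-f\|\le|g|\,\|\nabla f\|$ for all $g\in\Ga$. Choose $g_1,\dots,g_b\in S$ whose classes form a basis of $H$. For $z=\sum z_j[g_j]\in H\otimes\mathbb C$, put
$$Y_1(z)=\tfrac12\sum_jz_j\big(\pi(g_j)-\pi(g_j^{-1})\big).$$
Then $\|Y_1(z)f\|\ll\|z\|\,\|\nabla f\|$, and $Y_1(z)$ is skew-adjoint for real $z$. The next lemma is a form of the sector estimate for centered walks (cf.\ \cite{Du}).

\begin{lem}\label{taylor}
For $g\in\Ga$ and $f,f'\in\HH$,
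$$\big\langle(\pi(g)-1-Y_1([g]))f,f'\big\rangle\ll|g|^2\|\nabla f\|\,\|\nabla f'\| .$$
\end{lem}
\begin{proof}
Denote the left side by $d(g)$, and put $A=\|\nabla f\|\,\|\nabla f'\|$. Then $d(e)=0$ and
$$d(gg')-d(g)-d(g')=\big\langle(\pi(g')-1)f,(\pi(g^{-1})-1)f'\big\rangle\ll|g||g'|A .$$
Also $d(g_j)=-\frac12\langle(\pi(g_j)-1)f,(\pi(g_j)-1)f'\rangle\ll A$. Each element of $S$ has a positive power which is a product of commutators and of elements $g_j^{\pm1}$. Applying the displayed estimate to these finitely many relations gives $d\ll A$ on $S$. The lemma follows by induction on $|g|$.
\end{proof}

For a parameter $R\ge1$, we write $A\lesssim A'$ if $A\le CR^CA'$ for a constant $C$ independent of $R$.

\begin{prop}\label{main}
Suppose that $\sfh(u_0)=0$, and let $\phi\in\mathcal S$. There exist a closed coordinate cube $U_0\subset U$ with $u_0$ in its interior, and $C_0>0$, with the following property. For every $R\ge1$, there is a smooth operator-valued function $\mathsf M(T,u,y)$, defined for $T\ge C_0R^6$, $u\in U_0$ and $y\in H$ with $\|y\|\le1$, such that
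$$\|\partial\mathsf M\|\lesssim1 .$$
If $v=Tu$ with $T,u$ in this range and $\|\sfh(u)\|\le R/\sqrt T$, then
$$\pi(M_v^\phi)=\mathsf M\big(T,u,\sqrt T\,\sfh(u)/R\big),$$
and for all $f\in\HH$,
\begin{equation}\label{ortho}
\begin{gathered}
\|\pi(M^\phi_v)\nabla^*\|\lesssim T^{-1/2},\\
\|\pi(M^\phi_v)f-(M^\phi_v)^\circ f\|\lesssim T^{1/2}\|\nabla f\|+T^{-1}\|f\| .
\end{gathered}
\end{equation}
\end{prop}
\begin{proof}
By \eqref{highpart}, it suffices to treat $\phi_0$.

\smallskip
\noindent{\it Step 1: the drift as an independent variable.}
We have $\pi(D_\zeta)=k(\zeta)-Y_1(h(\zeta))+Y_2(\zeta)$, where
$$Y_2(\zeta)=\sum_gD_\zeta(g)\big(\pi(g)-1-Y_1([g])\big).$$
By Lemma \ref{taylor}, $\langle Y_2(\zeta)f,f'\rangle$ and all its derivatives in $\zeta$ are $O(\|\nabla f\|\,\|\nabla f'\|)$. Define
$$\sfD=Tk(\zeta)-Y_1(z)+TY_2(\zeta),\qquad z=T\big(h(\zeta)-h(\zeta_u)\big)+\kappa_uR\sqrt T\,y .$$
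When $y=\sqrt T\,\sfh(u)/R$, we have $\sfD=T\pi(D_\zeta)$. At each value of the parameters, we use the norms
$$\|f\|_+^2=\varrho\|f\|^2+T\|\nabla f\|^2,\qquad\|f\|_-=\sup_{\|f'\|_+\le1}|\langle f,f'\rangle| ,$$
which satisfy $\|f\|_-\le\|f\|\le\|f\|_+$. By Taylor's formula, $T(h(\zeta)-h(\zeta_u))$ is a combination of $1+i\tau$ and the $\sqrt T\omega_j$ with tame coefficients. Since $\varrho\le T$, this gives $\|\partial_\tau^n\partial z\|\ll R\sqrt{T\varrho}\,\varrho^{-n}$. Therefore
\begin{equation}\label{upper}
\big\|\partial_\tau^n\partial\big(\sfD-Tk(\zeta)\big)f\big\|_-\ll R\varrho^{-n}\sqrt T\,\|\nabla f\| .
\end{equation}
Together with \eqref{scalar}, this yields $\|\partial_\tau^n\partial\sfD\|_{+\to-}\ll R\varrho^{-n}$.

\smallskip
\noindent{\it Step 2: coercivity.}
We claim that
\begin{equation}\label{coercive}
|\langle\sfD f,f\rangle|\gg R^{-2}\|f\|_+^2 .
\end{equation}
Put $h_u'=dh(\zeta_u)\circ J_u$ and
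$$\sfD^\flat=\kappa_u(1+i\tau)+Q_u(\omega)-i\sqrt T\,Y_1(h'_u\omega)-\kappa_uR\sqrt T\,Y_1(y)+TY_2(\zeta_u).$$
We have $T(h(\zeta)-h(\zeta_u))=i\sqrt T\,h'_u\omega+O(\varrho)$ and $\|\zeta-\zeta_u\|\ll\sqrt{\varrho/T}$. With \eqref{scalar}, this shows that
\begin{equation}\label{frozen}
\|\sfD-\sfD^\flat\|_{+\to-}\ll\sqrt{\varrho/T},
\end{equation}
with a constant independent of $R$.

Let $\|f\|=1$, and write $\sfd=\|\nabla f\|$, $q=\langle\sfD^\flat f,f\rangle$ and $A=1+\|\omega\|^2+T\sfd^2$, so that $\|f\|_+^2=A+|\tau|$. Define $\chi_f\in H^*$ by $\langle Y_1(\cdot)f,f\rangle=-i\chi_f$. Then $\|\chi_f\|\ll\sfd$, and
$$\Re q=\kappa_u+Q_u(\omega)-\sqrt T\,\chi_f(h_u'\omega)+T\Re\langle Y_2(\zeta_u)f,f\rangle .$$
We show that $\Re q\gg A$. Replacing $u$ by $u_0$ changes the right side by $O(\|u-u_0\|A)$, so we may assume that $u=u_0$. Since $k(0)=0$ and $h(0)=0$, we have $Y_2(0)=1-\pi(\sfp)$. So the last term is $T\mathcal E$, where
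$$\mathcal E=\tfrac12\sum_g\sfp(g)\|\pi(g)f-f\|^2\gg\sfd^2 .$$
By Lemma \ref{taylor}, $|\chi_f(g)|\le\|\pi(g)f-f\|+O(|g|^2\sfd^2)$, and hence
$$\tfrac12\sum_g\sfp(g)\chi_f(g)^2\le\mathcal E+O(\sfd^3).$$
The quadratic Taylor term of $-k(\omega,\chi)$ at the origin is
$$Q_{u_0}(\omega)-\chi(h'_{u_0}\omega)+\tfrac12\sum_g\sfp(g)\chi(g)^2 ,$$
and it is positive definite by Proposition \ref{low}. So for some $c>0$, it remains at least $c\|\omega\|^2$ after its last term is multiplied by $1-c$. Taking $\chi=\sqrt T\chi_f$, we obtain
$$\Re q\ge\kappa_{u_0}+c\|\omega\|^2+T\big(c\,\mathcal E-O(\sfd^3)\big).$$
This gives $\Re q\gg A$ when $\sfd$ is less than some fixed $\sfd_0>0$. When $\sfd\ge\sfd_0$, we have $\sqrt T\chi_f(h'_{u_0}\omega)\ll\sqrt{\varrho/T}\cdot T\sfd^2$. This term is then absorbed by $T\mathcal E$, and again $\Re q\gg A$.

On the other hand, $\Im q=\kappa_u\tau+O(R\sqrt T\sfd+T\sfd^2)=\kappa_u\tau+O(R^2+A)$. Hence there is a constant $C$ such that
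$$|q|\ge C^{-1}\quad\text{and}\quad\|f\|_+^2\le C(|q|+R^2).$$
If $\varrho\ge2CR^2$, then $|q|\ge\|f\|_+^2/(2C)$, and \eqref{coercive} follows from \eqref{frozen} because $\varrho/T$ is small. If $\varrho\le2CR^2$, we use $|q|\gg R^{-2}\|f\|_+^2$ and $\sqrt{\varrho/T}\ll C_0^{-1/2}R^{-2}$, with $C_0$ large. This proves \eqref{coercive}. None of the smallness conditions used depends on $R$.

\smallskip
\noindent{\it Step 3: integration.}
By \eqref{coercive} and the Lax--Milgram theorem, $\sfD$ is invertible and $\|\sfD^{-1}\|_{-\to+}\ll R^2$. Differentiating $\sfD^{-1}$ and using Step 1, we get
\begin{equation}\label{symbol}
\|\partial_\tau^n\partial\,\sfD^{-1}\|_{-\to+}\lesssim\varrho^{-n}.
\end{equation}
Define $\mathsf M$ by the right side of \eqref{lowpart}, with $\sfD$ in place of $T\pi(D_\zeta)$. Integrate by parts $n$ times in $\tau$, where $n$ is so large that $\varrho^{-n}$ is integrable. Since $\hat\phi_0(\xi)$ and $E_\zeta$ are tame, \eqref{symbol} gives $\|\partial\mathsf M\|\lesssim1$.

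If $M\in\mathcal A$ and $M^\circ=0$, then $\pi(M)=\sum_g M(g)(\pi(g)-1)$, and so
$$\|\pi(M)f\|_-\ll\|M\|_{\mathcal A}\,T^{-1/2}\|f\|,\qquad\|\pi(M)f\|\ll\|M\|_{\mathcal A}\|\nabla f\| .$$
Apply the first bound to $M=E_\zeta*(g-1)$, $g\in S$, and to its derivatives in $\tau$. The same integration by parts then gives the first estimate in \eqref{ortho}. For the second estimate, we use the identity
$$\sfD^{-1}\pi(E_\zeta)f-\frac{E_\zeta^\circ}{Tk(\zeta)}f=\sfD^{-1}\Big[\big(\pi(E_\zeta)-E_\zeta^\circ\big)f-\frac{E_\zeta^\circ}{Tk(\zeta)}\big(\sfD-Tk(\zeta)\big)f\Big].$$
By the second bound above, \eqref{scalar} and \eqref{upper}, the $n$-th derivative in $\tau$ of the bracket has norm $\|\cdot\|_-$ at most $O(R\varrho^{-n}\sqrt T\|\nabla f\|)$. We conclude by \eqref{symbol} as before.
\end{proof}

\section{A criterion for maximal inequalities}\label{sec.max}
The operators $P_t=e^{-t\nabla^*\nabla}$ are the images under $\pi$ of symmetric probability measures on $\Ga$, and they form a symmetric diffusion semigroup. By the spectral theorem,
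$$\|\nabla P_t\|\le t^{-1/2},\qquad\|f-P_tf\|\le t^{1/2}\|\nabla f\| .$$
Put $\Delta_0=1-P_1$ and $\Delta_l=P_{2^{l-1}}-P_{2^l}$ for $l\ge1$. These are positive semidefinite operators with $\sum_l\Delta_l\le1$. Stein \cite[Chapters III and IV]{St} proved that $\sup_t|P_tf|$ and $(\int_0^\infty t|\partial_tP_tf|^2\,dt)^{1/2}$ have $L^p$ norm $O_p(\|f\|_p)$ for $1<p<\infty$. By the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{stein}
\Big\|\sup_{t>0}|P_tf|\Big\|_p+\Big\|\Big(\sum_l|\Delta_lf|^2\Big)^{1/2}\Big\|_p\ll_p\|f\|_p .
\end{equation}

The function $\mathsf M$ of Proposition \ref{main} is known to come from a positive measure only on a part of its domain. For this reason, the following criterion allows arbitrary sets of parameters.

\begin{prop}\label{criterion}
Fix $d\ge1$. For $j\ge0$, let $\Theta_j\subset[0,1]^d$ be countable, and let $M_{j,\theta}\in\ell^1(\Ga)$, $\theta\in\Theta_j$, be non-negative with $M_{j,\theta}^\circ\ll1$. Suppose that, uniformly in $j$,
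\begin{enumerate}
\item the map $\theta\mapsto\pi(M_{j,\theta})$ has a smooth extension to $[0,1]^d$ whose $C^n$ norm is $\lesssim1$ for each $n$;
\item each $M_{j,\theta}$ satisfies \eqref{ortho} with $T=2^j$.
\end{enumerate}
Then $\|\sup_{j,\theta}|\pi(M_{j,\theta})f|\|_p\lesssim\|f\|_p$ for every $1<p<\infty$. Moreover, for $f\in L^2(X)$,
$$\lim_{j\to\infty}\sup_{\theta\in\Theta_j}\big|\pi(M_{j,\theta})f-M_{j,\theta}^\circ\,\E f\big|=0\quad\text{almost everywhere}.$$
\end{prop}
\begin{proof}
Our bounds will not depend on the sets $\Theta_j$. So in proving them we may assume, by monotone convergence, that there are only finitely many pairs $(j,\theta)$. Put
$$V_j(\theta)=\pi(M_{j,\theta})-M_{j,\theta}^\circ P_{2^j},\qquad\mathfrak Mf=\sup_{j,\theta}\big(\pi(M_{j,\theta})+P_{2^j}\big)|f| .$$
Since $M^\circ=\langle\pi(M)1,1\rangle$, the map $V_j$ also satisfies (1). By (2), each $V=V_j(\theta)$ satisfies
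\begin{equation}\label{Vj}
\|V\nabla^*\|\lesssim2^{-j/2},\qquad\|Vf\|\lesssim2^{j/2}\|\nabla f\|+2^{-j}\|f\| .
\end{equation}
By \eqref{stein}, in order to bound $\mathfrak M$ it suffices to bound $\sup_{j,\theta}|V_j(\theta)f|$.

\smallskip
\noindent{\it Step 1: removing the parameter.}
Fix a large integer $n$. For $k\ge0$, partition $[0,1]^d$ into dyadic cubes of side $2^{-k}$. For each such cube $Q$, consider the space of restrictions to $Q\cap\Theta_j$ of real polynomials of degree less than $n$. Let $d'\le n^d$ be its dimension. Choose nodes $\theta_1,\dots,\theta_{d'}\in Q\cap\Theta_j$ which maximize the absolute value of the determinant of the values of a basis. By Cramer's rule, the corresponding Lagrange functions $l_1,\dots,l_{d'}$ are bounded by $1$ on $Q\cap\Theta_j$. Define $I_kV_j=\sum_\iota l_\iota V_j(\theta_\iota)$ on $Q\cap\Theta_j$, and put $I_{-1}=0$.

The operator $I_k$ reproduces polynomials of degree less than $n$ on each cube. Hence $\|V_j-I_kV_j\|\lesssim2^{-kn}$ by Taylor's formula, and $I_k-I_{k-1}=I_k(1-I_{k-1})$. Also $I_kV_j=V_j$ for large $k$, as $\Theta_j$ is finite. It follows that
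\begin{equation}\label{chain}
\sup_{\theta\in\Theta_j}|V_j(\theta)f|\le\sum_{k\ge0}\ \sum_{1\le\iota\le n^d2^{kd}}|W_{j,k,\iota}f| ,
\end{equation}
where each $W_{j,k,\iota}$ is either zero or the value of $V_j-I_{k-1}V_j$ at a node of level $k$. This operator has norm $\lesssim2^{-kn}$ on $\HH$. It is a combination of at most $n^d+1$ operators $V_j(\theta)$, with coefficients bounded by $1$. So it satisfies \eqref{Vj}, it is uniformly bounded on every $L^p$, and $|W_{j,k,\iota}f|\ll_n\mathfrak Mf$.

\smallskip
\noindent{\it Step 2: the case $p=2$.}
Fix $k,\iota$ and write $W_j=W_{j,k,\iota}$. Since $1=P_{4^j}+\sum_{l\le2j}\Delta_l$, we have
$$\sup_j|W_jf|\le\sum_j|W_jP_{4^j}f|+\sum_{t\in\Z}G_tf,\qquad G_tf=\Big(\sum_{j\ge|t|}|W_j\Delta_{j+t}f|^2\Big)^{1/2}.$$
We claim that $\|W_j\Delta_l\|\lesssim2^{-|j-l|/2}$ for $l\le2j$. For $l\le j$, write $\Delta_l=\nabla^*\int\nabla P_{t}\,dt$, where the integral is over a subinterval of $[0,2^l]$, and use the first bound in \eqref{Vj}. For $j<l\le2j$, use the second bound. The second bound also gives $\|W_jP_{4^j}\|\lesssim2^{-j/2}$. Now $\|W_j\Delta_l^{1/2}\|^2\le\|W_j\Delta_l\|\,\|W_j\|$ and $\sum_l\|\Delta_l^{1/2}f\|^2\le\|f\|^2$. Therefore
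\begin{equation}\label{L2}
\begin{gathered}
\|G_tf\|_2\lesssim2^{-|t|/4-kn/2}\|f\|_2,\\
\|W_jP_{4^j}f\|_2\lesssim2^{-j/4-kn/2}\|f\|_2 .
\end{gathered}
\end{equation}
If $n>2d$, we may sum over $t,j,k,\iota$. By \eqref{chain}, $\|\mathfrak Mf\|_2\lesssim\|f\|_2$. Interpolation with $L^\infty$ covers all $p\ge2$.

\smallskip
\noindent{\it Step 3: the case $p<2$.}
We argue as in \cite{NSW}. Suppose that $\|\mathfrak Mf\|_q\lesssim\|f\|_q$ for some $1<q\le2$, and let $1/p_0=\frac12(1+1/q)$. The map $(f_j)\mapsto(W_jf_j)$ is bounded on $L^1(\ell^1)$. It has norm $\lesssim1$ on $L^q(\ell^\infty)$, because $|W_jf_j|\ll\mathfrak M(\sup_l|f_l|)$. By interpolation, it has norm $\lesssim1$ on $L^{p_0}(\ell^2)$, and \eqref{stein} gives $\|G_tf\|_{p_0}\lesssim\|f\|_{p_0}$.

Let $p_0<p<2$. Interpolating once more, we find that \eqref{L2} holds in $L^p$, with the exponents multiplied by some $\vartheta>0$ depending only on $p$ and $p_0$. Taking $n>2d/\vartheta$, we conclude that $\|\mathfrak Mf\|_p\lesssim\|f\|_p$. Every $p>1$ is reached after finitely many such steps.

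\smallskip
\noindent{\it Step 4: convergence.}
If $f=\nabla^*f'$, then $\|W_{j,k,\iota}f\|_2\lesssim2^{-j/4-kn/2}\|f'\|$ and $\|P_{2^j}f\|_2\le2^{-j/2}\|f'\|$. By \eqref{chain}, the function $\sum_j\sup_\theta|\pi(M_{j,\theta})f|$ lies in $L^2$. Since $\E f=0$, the convergence statement holds for $f$. It is trivial for $f\in\ker\nabla$. These two subspaces span a dense subspace of $L^2(X)$, and the maximal inequality extends the statement to its closure.
\end{proof}

\section{Ergodic theorems}\label{sec.erg}
We identify each average with the corresponding probability measure on $\Ga$. Once the maximal inequality is known, convergence needs to be proved only for $0\le f\le1$. For such $f$, it is enough to show that the upper limit is at most $\E f$ almost everywhere, since this can also be applied to $1-f$.

\medskip
\noindent{\bf Proof of Theorem \ref{m2}.}
On $\CC$ we have $\|v\|\asymp\psi_\Ga(v)$. After multiplying $R$ by a constant, we may thus assume that $\CC(R)$ consists of the vectors $v=Tu$ with $u\in\CC\cap U$ and $\|\sfh(u)\|\le R/\sqrt T$. There are only countably many sets $\Ga_v$. Choosing one $v\in\CC(R)$ for each of them, we may restrict $v$ to a countable set.

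Let $\phi\ge0$ belong to $\mathcal S$. Cover the compact set $\{u\in\CC\cap U:\sfh(u)=0\}$ by the interiors of finitely many cubes $U_0$ given by Proposition \ref{main}. If $C_0$ is large and $Tu\in\CC(R)$ with $T\ge C_0R^6$, then $\|\sfh(u)\|\le C_0^{-1/2}$, so $u$ lies in one of these cubes. For each cube, apply Proposition \ref{criterion} to the measures $M_v^\phi$ with $C_0R^6\le2^j\le T<2^{j+1}$, parametrized by
$$\theta=\big(\log_2T-j,\ u,\ \sqrt T\,\sfh(u)/R\big).$$
Its hypotheses hold by Propositions \ref{LLT} and \ref{main}. So for $v\in\CC(R)$ with $T\ge2C_0R^6$, we obtain
\begin{equation}\label{smoothed}
\Big\|\sup_v|\pi(M_v^\phi)f|\Big\|_p\lesssim\|f\|_p,\qquad\lim_{v\to\infty}\big(\pi(M_v^\phi)f-(M_v^\phi)^\circ\,\E f\big)=0,
\end{equation}
where the limit holds almost everywhere for $f\in L^2(X)$.

Take $\phi\ge\one_B$. By Proposition \ref{LLT}, $\sigma_v\ll M_v^\phi$ for large $T$. This gives the maximal inequality in the range $T\ge2C_0R^6$. The rest of $\CC$ is covered by $O(R^{6r})$ unit balls with centers $v'\in\CC$. On each of them, Proposition \ref{LLT} gives $\sigma_v\ll\sigma'_{v'}$, where $\sigma'$ is the average defined by a fixed large ball in place of $B$. So this range contributes $O(R^{6r}\|f\|_p)$.

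Now let $0\le f\le1$, $0<\e<1$ and $u_0\in\CC\cap U$, and put $F=e^{1+\psi_{u_0}}\one_B$. There is $\phi\in\mathcal S$ with $\phi\ge F$ and $\int\phi\le(1+\e)\int F$. Indeed, take a compactly supported continuous function $F'\ge0$, strictly larger than $e^{1+\psi_{u_0}}$ on $\overline B$ and with integral close to $\int F$, and convolve it with a non-negative approximate identity in $\mathcal S$. By Proposition \ref{LLT} and \eqref{compare},
$$\sigma_v\le(1+2\e)\,M_v^\phi/(M_v^\phi)^\circ$$
for $u$ near $u_0$ and $T$ large. Finitely many such neighborhoods cover $\CC\cap U$. So \eqref{smoothed} gives $\limsup_v\sigma_vf\le(1+2\e)\E f$ almost everywhere, and we let $\e\to0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{m3}.}
The maximum of $\psi_\Ga$ on $\LL\cap\{N=1\}$ exists and is positive. We rescale $N$ so that it equals $1$. Then $\psi_\Ga\le N$, and by the Hahn--Banach theorem there is a linear form $\psi$ with $\psi_\Ga\le\psi\le N$. By Theorem \ref{known}(3), the maximum is attained at a single vector $u=u_N$, which lies in $U$, and $\psi=\psi_u$.

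For $z\in\ker\psi$ tending to $0$, we have
$$\psi_\Ga(u+z)=1-q_1(z)+o(\|z\|^2),\qquad N(u+z)=1+q_2(z)+o(\|z\|^2),$$
where $q_1,q_2$ are quadratic forms, $q_2\ge0$, and $q_1$ is positive definite by Lemma \ref{critical}. Let $\CC$ be the cone over a small closed ball about $u$ in $u+\ker\psi$. Write $v\in\CC$ as $v=tu+\sqrt t\,z$ with $z\in\ker\psi$. With a suitable normalization, $dv=t^{(r-1)/2}\,dt\,dz$. Moreover, $N(v)\ge t$ and $t\ll\psi_\Ga(v)\le t-c\|z\|^2$ for some $c>0$.

Let $B$ be the ball of radius $\e$ about $0$, and define a measure on $\Ga$ by
$$\iota_T=\frac1{\vol B}\int_{v\in\CC,\ N(v)\le T}\one_{\Ga_v}\,dv=\frac1{\vol B}\int_{v\in\CC,\ N(v)\le T}\#\Ga_v\cdot\sigma_v\,dv .$$
By Proposition \ref{LLT},
\begin{equation}\label{gauss}
\#\Ga_v\,dv\ll e^{t-c\|z\|^2}\,dt\,dz\quad\text{on }\CC .
\end{equation}
Dominated convergence in the variables $(t-T,z)$ then gives
\begin{equation}\label{mass}
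\lim_{T\to\infty}e^{-T}\iota_T^\circ=c_\e:=\frac{c_B(u)}{\vol B}\int_{\ker\psi}e^{-q_1(z)-q_2(z)}\,dz>0 .
\end{equation}
Let $\Ga'(T)$ be the set of $\ga\in\Ga(T)$ with $\mu(\ga)+B\not\subset\CC$. Outside any conical neighborhood of $u$, we have $\psi_\Ga<(1-c')N$ for some $c'>0$. Hence \eqref{conv} gives $\#\Ga'(T)\ll e^{(1-c')T}$. If $C$ is a Lipschitz constant of $N$, then
\begin{equation}\label{sandwich}
\iota_{T-C\e}\le\one_{\Ga(T)}\le\iota_{T+C\e}+\one_{\Ga'(T)} .
\end{equation}
In particular, $\#\Ga(T)\asymp e^T$.

\smallskip
(1) Suppose that $\sfh(u)=0$. Since $\sfh$ is smooth and homogeneous, $\|\sfh(v)\|\ll\sqrt t\,\|z\|$ on $\CC$. Thus $v\in\CC(R_z)$, where $R_z=C'(1+\|z\|)$ for a constant $C'\ge1$. For $f\ge0$, \eqref{gauss} yields
$$\sup_Te^{-T}\pi(\iota_T)f\ll\int_{\ker\psi}e^{-c\|z\|^2}\sup_{v\in\CC(R_z)}\sigma_vf\,dz .$$
By Theorem \ref{m2}, the right side has $L^p$ norm $O(\|f\|_p)$. The same is true of $\sum_{n\ge1}e^{-n}\pi(\one_{\Ga'(n)})f$. So the maximal inequality follows from \eqref{sandwich}.

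Let $0\le f\le1$. For almost every $x$, we have $\sigma_vf(x)\to\E f(x)$ as $v\to\infty$ in $\CC(R)$, for all integers $R\ge1$ at once. The argument which gave \eqref{mass} then shows that $e^{-T}\pi(\iota_T)f(x)\to c_\e\,\E f(x)$. By \eqref{sandwich}, $\limsup_T\beta^N_Tf\le e^{2C\e}\,\E f$ almost everywhere, and we let $\e\to0$. The corresponding statement for $\sigma_{Tu}$ is a special case of Theorem \ref{m2}.

\smallskip
(2) Let $\nu_T$ be either $\beta_T^N$, with $u=u_N$, or $\sigma_{Tu}$, with $u\in U$. Suppose that $\sfh(u)\ne0$. Choose a surjective homomorphism $\chi:\Ga\to\Z$ with $c_\chi:=\chi(\sfh(u))>0$. The measure $\nu_T$ is uniform on a subset of $\{\psi_u\circ\mu\le T+O(1)\}$ with $e^{T-o(T)}$ elements. So by Lemma \ref{LD},
\begin{equation}\label{LLN}
\lim_{T\to\infty}\nu_T\{\ga:|\chi(\ga)-c_\chi T|>\eta T\}=0\quad\text{for every }\eta>0 .
\end{equation}
Let $\Ga$ act on the group $X$ of $2$-adic integers, with Haar measure, by $\ga x=x+\chi(\ga)$. This action is ergodic. For $n\ge2$, let $L_n\ge2^{n+1}$ be a large power of $2$. Let $A_n$ be the set of $x\in X$ which are congruent modulo $L_n$ to an integer of absolute value less than $2^{-n-1}L_n$. Then $m(A_n)\le2^{-n}$.

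Given any $x\in X$, choose $T$ such that $c_\chi T$ is the integer in $[L_n,2L_n)$ congruent to $x$ modulo $L_n$. If $L_n$ is large enough, \eqref{LLN} gives $\pi(\nu_T)\one_{A_n}(x)\ge1-1/n$. So the maximal inequality fails for every $p<\infty$. For $A=\bigcup_{n\ge2}A_n$, we get $\limsup_T\pi(\nu_T)\one_A=1$ everywhere. By Fatou's lemma, the lower limit has integral at most $m(A)\le1/2$. Hence $\pi(\nu_T)\one_A$ diverges on a set of positive measure. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{m1}.}
The gauge $N=\|\cdot\|$ and the function $\psi_\Ga$ are $\ii$-invariant. So $\ii u_N=u_N$ by uniqueness, and $\sfh(u_N)=0$ by Corollary \ref{driftcor}. Now apply Theorem \ref{m3}(1). \qed

\medskip
\noindent{\bf Proof of Corollary \ref{m4}.}
Let $G=\SL_3(\br)$, and let $N$ be the first diagonal entry on $\fa$. This is a gauge, and $N(\mu(g))=\log\|g\|$. Choose $g\in\SL_3(\Z)$ with irreducible characteristic polynomial and positive eigenvalues. Its middle eigenvalue is not $1$. So after replacing $g$ by $g^{-1}$ if necessary,
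$$l:=N(\lambda(g))<l':=N(\lambda(g^{-1})).$$
Put $\bar l=(l+l')/2$, and fix $k$ with $(\log k)/l>(\log2k)/\bar l$.

Choose conjugates $g_1,\dots,g_k$ of $g$ in $\SL_3(\Z)$ such that their $2k$ attracting and repelling flags are pairwise in general position, and such that the Lie algebras of their centralizers generate $\mathfrak{sl}_3(\br)$. These are non-empty Zariski open conditions on the conjugating elements. The centralizer of $g_j$ is the norm one torus of a cubic field, which has no proper non-trivial subtorus defined over $\mathbb Q$. So it is the Zariski closure of $\langle g_j^n\rangle$ for every $n\ge1$. Hence $\Ga=\langle g_1^n,\dots,g_k^n\rangle$ is Zariski dense.

By Benoist's estimate for products of proximal elements \cite{Be1}, there exists $C$ such that for all large $n$, every reduced word $\ga=s_1\cdots s_q$ in the elements $g_j^{\pm n}$ satisfies
$$\Big\|\mu(\ga)-\sum_{j=1}^q\lambda(s_j)\Big\|\le Cq .$$
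So for large $n$, the group $\Ga$ is free and satisfies \eqref{anosov}, and Theorem \ref{m1} applies to it. Let $\chi:\Ga\to\Z$ send each $g_j^n$ to $1$. After enlarging $C$, we have
$$\Big|\log\|\ga\|-n\bar l\,|\ga|+n(\bar l-l)\chi(\ga)\Big|\le C|\ga| .$$
Counting positive words, we see that $\#\Ga(T)$ has exponential growth rate at least $(\log k)/(nl+C)$. Suppose that $\sfh(u_N)=0$. Then Lemma \ref{LD} shows that for each $\eta>0$, most elements of $\Ga(T)$ satisfy $|\chi(\ga)|\le\eta T$. Letting $\eta\to0$, we find that the growth rate is at most $(\log2k)/(n\bar l-C)$. For large $n$, this contradicts the choice of $k$. Hence $\sfh(u_N)\ne0$, and Theorem \ref{m3}(2) completes the proof. \qed

\end{document}
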